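# Uniformisation of Flat Conformal Structures in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that a closed, conformally flat manifold of sufficiently high dimension is Kleinian, with convex cocompact holonomy, whenever its holonomy factors through a free group, a surface group or, more generally, a group with a cubical hierarchy of given length. No hypothesis is made on the curvature, and the holonomy is not assumed to be discrete. We deduce the classification, in high dimensions, of closed, conformally flat manifolds with free or surface fundamental group, together with a finiteness theorem extending the sphere theorem of Kuiper.

## 1 - Introduction.

A flat conformal structure (FCS) on a manifold $M$ of dimension $n\geqslant 3$ is a conformal class of locally conformally flat metrics. Equivalently, it is given by a holonomy homomorphism $\pi_1(M)\rightarrow\mathrm{Mob}(n)=\mathrm{Isom}(\mathbb H^{n+1})$ together with an equivariant local diffeomorphism $\mathrm{dev}:\tilde M\rightarrow S^n$, called the developing map. The structure is Kleinian when $M$ is the quotient of an open subset of $S^n$ by a discrete group. This paper concerns the problem of determining which fundamental groups force a closed manifold to be Kleinian, and which manifolds then occur.

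The first results are due to Kuiper, who showed that the sphere is the only simply connected example [16] and then treated abelian groups [17]. Goldman [9] and Kamishima [12] extended this work to virtually nilpotent and virtually solvable holonomy respectively, and the amenable case is described by Matsumoto in [19]. For larger groups, the known uniformisation theorems require geometric hypotheses. Thus, when the scalar curvature is positive, Schoen and Yau [21] prove that the developing map is injective, and Izeki [11] proves that the holonomy is convex cocompact. We refer to Deng [7] for recent work under this hypothesis, and for its bearing on Yau's problem [24, Problem 2] of describing the fundamental groups of closed, conformally flat manifolds.

In general, the developing map need not be injective. The product of a closed hyperbolic manifold with a circle of generic length has indiscrete holonomy, and Kapovich [14] shows that every closed spin $4$-manifold is a connected summand of a closed, conformally flat manifold. To our knowledge, it has not been decided in any dimension $n\geqslant 3$ whether such behaviour can occur when the fundamental group is free and non-abelian.

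We show that it cannot when $n$ is large. The proof applies to groups of finite *depth*, which are defined in Section 2. Free groups have depth at most $1$, fundamental groups of aspherical surfaces have depth at most $2$, and any group acting freely on a $k$-dimensional CAT(0) cube complex has depth at most $k$.

**Theorem 1.1**

*For all $k$, there exists $n(k)$ with the following property. Let $M$ be a closed, connected manifold of dimension $n\geqslant n(k)$ with an FCS. Suppose that its holonomy is the composition of a surjection $\pi_1(M)\rightarrow\Gamma$ with a homomorphism $\rho:\Gamma\rightarrow\mathrm{Mob}(n)$, where $\Gamma$ has depth at most $k$. Let $\hat M$ be the corresponding $\Gamma$-cover of $M$. Then:*

*(i) the developing map $\mathrm{dev}:\hat M\rightarrow S^n$ is injective;*

*(ii) $\rho$ is faithful, and its image is discrete and convex cocompact; and*

*(iii) $M$ is conformally equivalent to the quotient of the domain of discontinuity of $\rho(\Gamma)$.*

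*Remark:* The bound must depend on $k$. Indeed, by [4], there are closed hyperbolic manifolds of every dimension whose fundamental groups embed in right-angled Artin groups. Their products with circles have fundamental groups of finite depth.

In the two simplest cases, we obtain the diffeomorphism type:

**Theorem 1.2**

*There exists $n_0$ such that, for every closed, connected, conformally flat manifold $M$ of dimension $n\geqslant n_0$:*

*(i) if $\pi_1(M)$ is free of rank $g\geqslant 1$, then $M$ is diffeomorphic to a connected sum of $g$ linear $S^{n-1}$-bundles over $S^1$; and*

*(ii) if $\pi_1(M)$ is the fundamental group of a closed, aspherical surface $\Sigma$, then $\chi(\Sigma)<0$, and $M$ is diffeomorphic to a linear $S^{n-2}$-bundle over $\Sigma$.*

*Remark:* $n_0$ is independent of the rank and of the genus. In particular, in these dimensions, a closed, simply connected manifold which is not a homotopy sphere never becomes conformally flat upon taking connected sums with copies of $S^1\times S^{n-1}$.

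For each group of finite depth, we also obtain an answer to Yau's problem in all sufficiently high dimensions:

**Theorem 1.3**

*Let $\Gamma$ be a finitely generated group of finite depth. Let $\mathcal M_n(\Gamma)$ be the set of diffeomorphism types of closed, conformally flat $n$-manifolds with fundamental group $\Gamma$.*

*(i) If $\Gamma$ is isomorphic to a convex cocompact subgroup of $\mathrm{Isom}(\mathbb H^m)$ for some $m$, then $\mathcal M_n(\Gamma)$ is finite and non-empty for all large $n$.*

*(ii) Otherwise, $\mathcal M_n(\Gamma)$ is empty for all large $n$.*

*Remark:* The constants $n(k)$ are effective but very large. We obtain no information in low dimensions, and we do not know whether depth may be replaced by cohomological dimension.

The proof begins with the hyperbolic end which Kulkarni and Pinkall [18] associate to an FCS. We try to extend it to a complete hyperbolic manifold, and we measure the incompleteness of a partial extension by the volume of a thin collar about its metric boundary. If the developing map is not injective, then this volume is bounded away from zero. On the other hand, we show that any partial extension may be replaced by another for which this volume is at most half as large. The points of the new manifold are classes of sections of the old one which are coherent with high probability. The gain in volume comes from an isoperimetric inequality, and this is where the depth of $\Gamma$ is used.

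The closest precedent for that inequality is due to Bowen [5], who uses $L^2$-Betti numbers to bound from below the Cheeger constants of complete hyperbolic manifolds with free fundamental group in even dimensions at least $4$. Our manifolds are incomplete and may have indiscrete holonomy, and we argue differently. We combine the local-to-global method of Garland [8], in the form developed for locally minimal cochains by Kaufman, Kazhdan and Lubotzky [15], with the expander decomposition of graphs (see [13]). The replacement procedure resembles the threshold dynamics of Merriman, Bence and Osher [20], and its analysis uses coning from a random vertex, as in Gromov's work [10].

The paper is organised in the following manner:

(a) In Sections 2 and 3, we define depth, recall the properties of hyperbolic ends, and prove the lower bound for the volume of the collar;

(b) In Sections 4 and 5, we prove the isoperimetric inequality;

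(c) In Sections 6 and 7, we show how the volume of the collar may be halved; and

(d) In Section 8, we prove Theorems 1.1, 1.2 and 1.3.

## 2 - Groups of Finite Depth.

**Definition 2.1**

*A group has **depth** $0$ if and only if it is trivial. For $k\geqslant 1$, a group has **depth at most** $k$ if and only if, for some $1\leqslant j\leqslant k$, it acts on a CAT(0) cube complex of dimension at most $j$ in such a manner that the stabiliser of every cube has depth at most $k-j$.*

The action on a point shows that depth at most $k-1$ implies depth at most $k$. By induction, depth does not increase upon passing to subgroups, and is subadditive under extensions. Taking $j=1$ at every stage yields the usual hierarchies by graphs of groups. Right-angled Artin groups, free-by-cyclic groups and pure braid groups therefore have finite depth. By [1], the fundamental group of every closed hyperbolic $3$-manifold has a finite index subgroup of depth at most $3$.

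**Lemma 2.2**

*If $\Gamma$ has depth at most $k$, where $k\geqslant 1$, then:*

*(i) $\Gamma$ has cohomological dimension at most $k$, and is thus torsion free; and*

*(ii) $\Gamma$ acts on a CAT(0) cube complex in such a manner that the stabilisers of all vertices and of all half-spaces have depth at most $k-1$.*

**Proof:** For an action on a contractible complex, $\mathrm{cd}(\Gamma)\leqslant\sup_C(\mathrm{cd}(\Gamma_C)+\dim C)$, where $C$ ranges over the cells (see [6, VIII.2]). This yields (i) by induction. For (ii), consider the action of Definition 2.1. The vertex stabilisers have the required depth. The stabiliser of a half-space acts on the bounding hyperplane, which is a CAT(0) cube complex of dimension at most $j-1$, with cube stabilisers of depth at most $k-j$. It thus has depth at most $k-1$. $\square$

## 3 - Hyperbolic Ends and Fillings.

Throughout the sequel, we denote:
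$$d=n+1,\qquad \mathbb H=\mathbb H^d,\qquad s=1/\sqrt d.$$
We fix a torsion free group $\Gamma$ and a homomorphism $\rho:\Gamma\rightarrow\mathrm{Isom}(\mathbb H)$.

A **$\Gamma$-domain** is a connected, not necessarily complete, hyperbolic $d$-manifold $U$ without boundary, furnished with a free, properly discontinuous, isometric action of $\Gamma$ and an equivariant local isometry $D:U\rightarrow\mathbb H$. It is then also a $\Gamma'$-domain for every subgroup $\Gamma'$ of $\Gamma$.

For $x\in U$, let $\Omega_x$ be the set of all $y\in\mathbb H$ such that the segment $[Dx,y]$ lifts to $U$ starting at $x$, and let $\sigma_x(y)$ be the end point of this lift. The set $\Omega_x$ is open and star-shaped, and $\sigma_x$ is a continuous section of $D$ over it. For fixed $y\in\Omega_x$, $\sigma_{x'}(y)=\sigma_x(y)$ for all $x'$ near $x$. We define:
$$b_U(x)=\mathrm{dist}(Dx,\mathbb H\setminus\Omega_x).$$
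This is the distance to the metric boundary of $U$. It is either $1$-Lipschitz or identically infinite, and $D$ maps the ball $B(x,b_U(x))$ isometrically onto a ball of $\mathbb H$. We write $b$ when no confusion can arise.

Let $M$, $\Gamma$, $\rho$ and $\hat M$ be as in Theorem 1.1. Suppose that $M$ is of hyperbolic type, that is, that $\tilde M$ is conformally equivalent to neither $S^n$ nor $\mathbb R^n$. We use the construction of [18], parametrised as in [22, Sections 4 to 6].

**Theorem 3.1 [Kulkarni, Pinkall]**

*The product $E=\hat M\times\,]0,\infty[$ carries the structure of a $\Gamma$-domain such that:*

*(i) $b_E(z,\tau)=\tau$;*

*(ii) every $(z,\tau)$ lies in an open subset $P$ of $E$ which $D$ maps isometrically onto an open half-space whose boundary is at distance $\tau$ from $D(z,\tau)$; and*

*(iii) $D$ extends to a local homeomorphism from $\hat M\times\,]0,\infty]$ into $\mathbb H\cup S^n$ which equals $\mathrm{dev}$ at $\tau=\infty$.*

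Here $P$ is the half-space lying over the maximal round ball associated to $z$, and $\tau\mapsto(z,\tau)$ is a unit speed geodesic normal to its boundary. We denote $E_1=\hat M\times\,]1,\infty[$.

**Definition 3.2**

*A **filling** is a $\Gamma$-domain $U$ which contains $E_1$ as an open subset, compatibly with $D$ and with the action of $\Gamma$. Its **collar volume** is:*
$$V(U)=\mathrm{Vol}(\{b_U<s\}/\Gamma).$$

Since $b_{E_1}\geqslant\tau-1$ and $M$ is compact, $E_1$ is a filling of finite collar volume.

**Lemma 3.3**

*If $\mathrm{dev}:\hat M\rightarrow S^n$ is not injective, then there exists $v_0>0$ such that $V(U)\geqslant v_0$ for every filling $U$.*

**Proof:** By Theorem 3.1 (iii), there are distinct points $x_0,x_1\in\hat M\times\,]2,\infty[$ such that $Dx_0=Dx_1$. Join them by a path of length $\ell$ in $E_1$. Choose $\varrho<1$ such that the translates of the ball $B_0=B(x_0,\varrho)\subseteq E_1$ are pairwise disjoint.

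Let $U$ be a filling, and denote $\beta=b_U(x_0)$ and $B=B(x_0,\beta)$. Since $D$ is injective over $B$, we have $1\leqslant\beta\leqslant\ell$. Some geodesic leaving $x_0$ exits $U$ at time $\beta$. If $y$ is its position at time $\beta-s/2$, then:
$$B(y,s/2)\subseteq B\cap\{b_U<s\}.$$
It thus suffices to bound, independently of $U$, the number of translates of $B$ containing a given point $x$. All these translates lie in $\sigma_x(\Omega_x)$, over which $D$ is injective. The corresponding translates of $B_0$ therefore have disjoint images in $B(Dx,\ell+1)$, and their number is bounded in terms of $d$, $\ell$ and $\varrho$. $\square$

## 4 - Weighted Complexes.

Fix $L\geqslant 1$, suppose that $d\geqslant 4L^2$, and denote:
$$t=L^2/d^2,\qquad r=4L/\sqrt d.$$
Let $P_t=e^{t\Delta}$ be the heat semigroup of $\mathbb H$ and let $h_t$ be its kernel.

**Lemma 4.1**

*(i) For all $x$, $\int_{B(x,r)}h_t(x,y)\,dy\geqslant 3/4$.*

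*(ii) For every Borel subset $S$ of $\mathbb H$, $P_t((P_t1_S)^2)\leqslant(P_{2t}1_S)^{6/5}$.*

*(iii) There exists a positive function $\psi$ such that $P_{2t}\psi\leqslant e^{-L^2/8}\psi$.*

**Proof:** The function $u=\cosh\mathrm{dist}(x,\cdot)$ satisfies $\Delta u=d\cdot u$. Thus $P_tu(x)-1\leqslant e^{L^2/d}-1\leqslant 2L^2/d$. Since $\cosh r-1\geqslant 8L^2/d$, (i) follows by Markov's inequality.

By [2, Theorem 3.1], when the Ricci curvature is bounded below by $\lambda$, every bounded, non-negative function $f$ satisfies:
$$P_t((P_tf)^2)^{1/2}\leqslant P_{2t}(f^q)^{1/q},\qquad q=1+(1+e^{2\lambda t})^{-1}.$$
Here $\lambda=1-d$, so that $e^{2\lambda t}\geqslant 1/2$ and $q\leqslant 5/3$. This proves (ii).

Finally, let $\psi$ be the height function of the upper half-space model raised to the power $(d-1)/2$. Then $\Delta\psi=-\frac14(d-1)^2\psi$, and (iii) follows. $\square$

Let $U$ be a $\Gamma$-domain. For a Borel subset $A$ of $\{b>3r\}$, we define $g_A:U\rightarrow[0,1]$ by:
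$$g_A(x)=\int_{A\cap B(x,r)}h_t(Dx,Dy)\,dy.$$
We say that $A$ is **thick** for $\Gamma$ if, in addition, it is $\Gamma$-invariant and $0<\mathrm{Vol}(A/\Gamma)<\infty$. By Fubini's theorem, $\int_{U/\Gamma}g_A\leqslant\mathrm{Vol}(A/\Gamma)$ for such a set. We define:
$$\kappa(\Gamma)=\sup_A\frac{1}{\mathrm{Vol}(A/\Gamma)}\int_{U/\Gamma}g_A^2,$$
where $A$ ranges over all thick sets, and the supremum is zero if there are none. We define $\kappa(\Gamma')$ for subgroups $\Gamma'$ using the same domain $U$.

We will discretise this quantity using two-dimensional simplicial complexes in which each vertex $u$ and each edge $e$ has a positive mass, $m(u)$ or $m(e)$, and each triangle has a non-negative weight. The weight $w(e)$ of an edge is the sum of the weights of the triangles containing it. If $S$ is a set of edges at a vertex $u$, then $S^c$ denotes the set of the remaining edges at $u$, and:

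(i) $m(S)$ and $w(S)$ denote the total mass and weight of $S$, and $|S|=m(S)/m(u)$;

(ii) $I(S)$ denotes the total weight of the triangles at $u$ having two edges in $S$; and

(iii) $\partial(S)$ denotes the total weight of the triangles at $u$ having exactly one edge in $S$.

In particular:
$$w(S)=2I(S)+\partial(S).\tag{1}$$

**Lemma 4.2**

*Suppose that $\kappa(\Gamma)>\kappa>0$, and denote $\delta=\kappa^2/6$ and $c=\delta^2/100$. There exists a non-empty complex $Y$ as above, without isolated vertices, on which $\Gamma$ acts freely and cocompactly, preserving the masses, the weights and a proper $3$-colouring of the vertices, such that:*

*(i) for every edge $e$, $\delta m(e)\leqslant w(e)\leqslant m(e)$;*

*(ii) for every set $S$ of edges at a vertex, $I(S)\leqslant 2m(S)|S|^{1/5}$;*

*(iii) for every such set, $\partial(S)\geqslant c\min(w(S),w(S^c))$; and*

*(iv) if $Z$ is a set of vertices consisting of finitely many orbits of a subgroup $\Gamma'$, then the total weight, modulo $\Gamma'$, of the edges with both ends in $Z$ is at most $3\kappa(\Gamma')\sum_{u\in Z/\Gamma'}m(u)$.*

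**Proof:** By inner regularity, there exists a thick set $A$ such that $A/\Gamma$ is compact and $\int_{U/\Gamma}g_A^2>\kappa v$, where $v=\mathrm{Vol}(A/\Gamma)$. By the Cauchy-Schwarz inequality:
$$\int_{U/\Gamma}g_A^3\geqslant\kappa^2v=6\delta v.\tag{2}$$

Up to a null set, partition $A$ into Borel cells of positive volume which are freely permuted by $\Gamma$ with finitely many orbits. We say that two cells $\alpha$ and $\beta$, possibly equal, are adjacent when their distance is less than $2r$. We choose the cells to have diameter less than $r/2$, and to be so small that $h_{2t}(Dx,Dy)$ varies by at most a factor of $2$ over the product of any two adjacent cells. For adjacent cells, we define:
$$m(\alpha)=\mathrm{Vol}(\alpha),\qquad m(\alpha,\beta)=\int_\alpha\int_\beta h_{2t}(Dx,Dy)\,dy\,dx.$$
For any $x\in\alpha$, all cells adjacent to $\alpha$ lie in $B(x,3r)$, which $D$ identifies with a ball of $\mathbb H$. Consequently:
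$$\sum_\beta m(\alpha,\beta)\leqslant m(\alpha),\qquad\int_Ug_\alpha g_\beta\leqslant m(\alpha,\beta),\tag{3}$$
the second inequality following from the semigroup property. Likewise, if $S$ is a union of cells adjacent to $\alpha$, then, by Lemma 4.1 (ii):
$$\int_Ug_\alpha g_S^2\leqslant\int_\alpha\Big(\int_Sh_{2t}(Dx,Dy)\,dy\Big)^{6/5}dx\leqslant 2m(\alpha,S)\Big(\frac{m(\alpha,S)}{m(\alpha)}\Big)^{1/5}.\tag{4}$$

Let $Y_0$ be the complex whose vertices are the pairs $(\alpha,i)$, with colour $i\in\{1,2,3\}$ and mass $m(\alpha)$. Two vertices of different colours over adjacent cells $\alpha$ and $\beta$ are joined by an edge of mass $m(\alpha,\beta)$. Three pairwise joined vertices over $\alpha$, $\beta$ and $\beta'$ span a triangle of weight $\int_U g_\alpha g_\beta g_{\beta'}$.

Modulo $\Gamma$, the triangles have total weight at least $6\delta v$ by (2), and the edges have total mass at most $3v$ by (3). By (3) again, $w(e)\leqslant m(e)$ and $|S|\leqslant 2$. Property (ii) follows from (4).

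We now apply the following two operations, equivariantly and one orbit at a time, using the second only when the first is not available.

(A) If $w(e)<\delta m(e)$, delete $e$ together with the triangles containing it.

(B) If $S$ is a set of edges at $u$ such that $0<m(S)\leqslant m(S^c)$ and $\partial(S)<cm(S)$, delete the triangles counted by $\partial(S)$. Then split $u$ into two vertices, carrying $S$ and $S^c$ respectively, each with the same cell, colour and mass as $u$.

These operations preserve (ii) and the inequality $w(e)\leqslant m(e)$. Since there are finitely many orbits of edges and no edge is ever created, the process terminates.

The weight lost through (A) is at most $3\delta v$. When (B) is applied, (A) is not available, and so, by (1) and (ii):
$$\delta m(S)\leqslant w(S)\leqslant 4m(S)|S|^{1/5}+cm(S).$$
Thus $|S|\geqslant(\delta/8)^5$. We pay for this operation by charging $cm(e)$ to the end at $u$ of each edge $e$ of $S$. Each time that a given end is charged, the total mass of the edges at its vertex is at least halved. It is therefore charged at most $1+5\log_2(8/\delta)\leqslant 40/\delta$ times. The weight lost through (B) is thus at most $6v\cdot c\cdot 40/\delta<3\delta v$.

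It follows that some triangle survives. Let $Y$ be the final complex with its isolated vertices removed. Properties (i) and (iii) hold because neither operation is available. To prove (iv), let $B$ be the union of the cells of the vertices of $Z$. Distinct edges of $Y$ come from distinct edges of $Y_0$, and an edge over $\alpha$ and $\beta$ has weight at most $\int_U g_\alpha g_\beta$. Since there are three pairs of colours, the weight in question is at most:
$$3\int_{U/\Gamma'}g_B^2\leqslant 3\kappa(\Gamma')\mathrm{Vol}(B/\Gamma')\leqslant 3\kappa(\Gamma')\sum_{u\in Z/\Gamma'}m(u).\qquad\square$$

## 5 - The Isoperimetric Inequality.

For $\kappa\in\,]0,1[$, with $\delta$ and $c$ as in Lemma 4.2, we denote:
$$\eta=(c\delta/8)^5,\qquad\theta(\kappa)=c\delta\eta/12.$$
These numbers depend only on $\kappa$.

**Lemma 5.1**

*If $\kappa(\Gamma)>\kappa$ and $\Gamma$ acts on a CAT(0) cube complex $X$, then the stabiliser $\Gamma'$ of some vertex or of some half-space of $X$ satisfies $\kappa(\Gamma')\geqslant\theta(\kappa)$.*

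**Proof:** Let $Y$ be as in Lemma 4.2. Choose an equivariant map $\lambda$ from the vertices of $Y$ to the vertices of $X$ which minimises:
$$\sum_{e=uu'}w(e)\,\mathrm{dist}(\lambda(u),\lambda(u')).$$
Here the sum is over the orbits of edges, and the distance between two vertices is the number of hyperplanes separating them. The minimum is attained, since the sum takes only finitely many values below any given bound.

Suppose first that every edge has both ends mapped to the same point. Let $a$ be a vertex in the image of $\lambda$, let $\Gamma'$ be its stabiliser, and denote $Z=\lambda^{-1}(a)$. This set consists of finitely many $\Gamma'$-orbits. If $S$ is the set of all edges at $u\in Z$, then:
$$\delta m(S)\leqslant w(S)=2I(S)\leqslant 4m(S)|S|^{1/5}.$$
Thus $|S|\geqslant\eta$, and $w(S)\geqslant\delta\eta m(u)$. Summing over $Z/\Gamma'$ and applying Lemma 4.2 (iv), we obtain $\kappa(\Gamma')\geqslant\delta\eta/6$, which suffices.

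Otherwise, some hyperplane separates the images of the ends of some edge. Let $\Gamma'$ be the stabiliser of one of its half-spaces. We say that an edge or a triangle of $Y$ is *cut* when its vertices are not all mapped to the same side of this hyperplane. Since each edge is cut by only finitely many hyperplanes, there are finitely many $\Gamma'$-orbits of cut edges. All sums below are taken modulo $\Gamma'$.

Let $S_u$ be the set of cut edges at $u$. We claim that $w(S_u)\leqslant w(S_u^c)$. Indeed, suppose the contrary, and move $\lambda(u)$, equivariantly, to the nearest vertex of the opposite half-space. Every hyperplane crossed in this move separates $\lambda(u)$ from the whole of that half-space. Since no neighbour of $u$ lies in the orbit of $u$, the sum defining $\lambda$ strictly decreases, which is absurd. Thus, by (1) and Lemma 4.2 (iii):
$$I(S_u)\leqslant\tfrac12(1-c)w(S_u).\tag{5}$$
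Let $Z$ be the set of vertices $u$ such that $|S_u|>\eta$. By Lemma 4.2 (i) and (ii), for all $u\notin Z$:
$$I(S_u)\leqslant 2\eta^{1/5}\delta^{-1}w(S_u)=\tfrac14c\,w(S_u).\tag{6}$$

Let $Q>0$ be the total weight of the cut triangles. Each of these has exactly two cut edges, which meet at one vertex. The cut edges therefore have total weight $2Q$, and:
$$\sum_uI(S_u)=Q,\qquad\sum_uw(S_u)=4Q.$$
Denote $J=\sum_{u\in Z}w(S_u)$. By (5) and (6):
$$Q\leqslant\tfrac12(1-c)J+\tfrac14c(4Q-J),$$
so that:
$$J\geqslant\frac{4(1-c)}{2-3c}Q\geqslant(2+c)Q.$$
The cut edges with both ends in $Z$ thus have total weight at least $J-2Q\geqslant cQ$. On the other hand, $w(S_u)\geqslant\delta\eta m(u)$ for all $u\in Z$, so that $\sum_{u\in Z}m(u)\leqslant 4Q/(\delta\eta)$. Lemma 4.2 (iv) now yields $\kappa(\Gamma')\geqslant c\delta\eta/12$. $\square$

**Theorem 5.2**

*For all $k$, there exists $L=L(k)\geqslant 1$ with the following property. Suppose that $d\geqslant 4L^2$, that $\Gamma$ has depth at most $k$, and that $U$ is a $\Gamma$-domain. Let $f:U\rightarrow[0,1]$ be an invariant Lipschitz function such that $\{f>0\}$ is contained in $\{b>12L/\sqrt d\}$ and has finite volume modulo $\Gamma$. Then:*
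$$\int_{U/\Gamma}f\leqslant\frac{16L}{d}\int_{U/\Gamma}|\nabla f|.$$

**Proof:** Define $\kappa_0=1/4$ and $\kappa_{j+1}=\theta(\kappa_j)/2$, and choose $L$ such that $e^{-L^2/8}<\kappa_k$.

We first consider the trivial group. Let $A$ be thick for this group, let $\psi$ be as in Lemma 4.1 (iii), and let $R$ be the set of pairs of points of $A$ at distance less than $2r$. Since $R$ is symmetric:
$$\int_Ug_A^2\leqslant\iint_Rh_{2t}(Dx,Dy)\leqslant\iint_Rh_{2t}(Dx,Dy)\frac{\psi(Dy)}{\psi(Dx)}\leqslant e^{-L^2/8}\mathrm{Vol}(A).$$
Thus $\kappa(\{1\})<\kappa_k$. If $\kappa(\Gamma)$ were greater than $\kappa_0$, then $k$ applications of Lemmata 2.2 and 5.1 would yield $\kappa(\{1\})>\kappa_k$. It follows that $\kappa(\Gamma)\leqslant 1/4$.

Now let $A$ be thick for $\Gamma$. By the Cauchy-Schwarz inequality, $\int_{A/\Gamma}g_A\leqslant\frac12\mathrm{Vol}(A/\Gamma)$. Thus, by Lemma 4.1 (i):
$$\tfrac14\mathrm{Vol}(A/\Gamma)\leqslant\int_{A/\Gamma}\int_{B(x,r)\setminus A}h_t(Dx,Dy)\,dy\,dx.$$
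Applying this to the superlevel sets of $f$ and integrating over the level, we obtain:
$$\tfrac14\int_{U/\Gamma}f\leqslant\int_{\{f>0\}/\Gamma}\int_{B(x,r)}|f(x)-f(y)|\,h_t(Dx,Dy)\,dy\,dx.$$
We bound $|f(x)-f(y)|$ by integrating the derivative of $f$ along the geodesic from $x$ to $y$. The geodesic flow is injective and preserves the Liouville measure wherever it is defined, and the mean of $|\langle\nabla f,\xi\rangle|$ over unit vectors $\xi$ is at most $|\nabla f|/\sqrt d$. The right hand side is therefore at most $(r/\sqrt d)\int_{U/\Gamma}|\nabla f|$. Since $r/\sqrt d=4L/d$, this completes the proof. $\square$

## 6 - Random Triangles.

We henceforth suppose that $d\geqslant 10$, and $C$ will denote various absolute constants. For $o\in\mathbb H$, let $\nu_o$ be the probability measure whose density $p(o,y)$ is proportional to $(\cosh\mathrm{dist}(o,y))^{-2d}$.

In the Klein model centred at $o$, the Lebesgue density of $\nu_o$ is proportional to $(1-|y|^2)^{(d-1)/2}$. The direction of $y$ is thus uniformly distributed, and $|y|^2$ has the Beta distribution with parameters $d/2$ and $(d+1)/2$. In particular, $|y|^2$ tends to $1/2$ in probability as $d\rightarrow\infty$, and:
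$$\int(1-|y|^2)^{-4}d\nu_o=\prod_{j=1}^4\frac{2d+1-2j}{d+1-2j}\leqslant C.\tag{7}$$

**Lemma 6.1**

*Let $Z$ be a Borel subset of $\mathbb H\times\mathbb H$, and define $G(o)=(\nu_o\otimes\nu_o)(Z)$. Then:*

*(i) $G$ is $4\sqrt d$-Lipschitz; and*

*(ii) if $\mathrm{dist}(o,o')\leqslant Rs\leqslant 1/2$, then $G(o')\leqslant K(R)G(o)^{1/2}$, where $K(R)=2e^{32R^2}$.*

**Proof:** Let $\omega$ be the cosine of the angle at $o$ between $y$ and a fixed unit vector. With respect to $\nu_o$, this is a coordinate of a uniformly distributed point of $S^{d-1}$, so that $\mathbb E|\omega|\leqslant s$ and $\mathbb Ee^{a|\omega|}\leqslant 2e^{a^2/(2d)}$. The derivative of $\log p(o,y)$ along the fixed vector has modulus at most $2d|\omega|$, and (i) follows.

If this vector points towards $o'$, then, by the law of cosines:
$$p(o',y)/p(o,y)\leqslant(1-Rs|\omega|)^{-2d}\leqslant e^{4R\sqrt d|\omega|}.$$
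The square of this ratio thus has $\nu_o$-mean at most $K(R)$, and (ii) follows by the Cauchy-Schwarz inequality over $\mathbb H\times\mathbb H$. $\square$

**Lemma 6.2**

*Let $P_1$ be the set of points of a half-space of $\mathbb H$ lying at distance greater than $1$ from its boundary. Let $o$ be a point of $P_1$, and let $y$ and $y'$ be independent with law $\nu_o$. The probability that $[y,y']\subseteq P_1$ tends to $1$ as $d\rightarrow\infty$, uniformly in $o$.*

**Proof:** Let $\tau>1$ be the distance from $o$ to the boundary. In suitable Klein coordinates centred at $o$, the hyperbolic sine of the signed distance from $z$ to the boundary is:
$$(\sinh\tau+z_1\cosh\tau)/\sqrt{1-|z|^2}.$$
In probability, $|y|^2$ and $|y'|^2$ tend to $1/2$, whilst $\langle y,y'\rangle$, $y_1$ and $y'_1$ tend to $0$. Thus, with probability tending to $1$, every $z\in[y,y']$ satisfies $|z|^2\geqslant 1/5$ and $|z_1|\leqslant 1/20$. Since $(1-\coth(1)/20)\sqrt{5/4}>1$, the above quantity is then greater than $\sinh\tau$. $\square$

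Let $U$ be a filling. A **section** is a Borel map $\sigma$ from a Borel subset of $\mathbb H$ into $U$ such that $D\circ\sigma=\mathrm{Id}$. A pair $(y,y')$ is **good** for $\sigma$ when $\sigma$ is defined at both points and $[y,y']$ lifts to a segment from $\sigma(y)$ to $\sigma(y')$. All other pairs are **bad**. We define the **defect** of $\sigma$ at $o$ by:
$$\mathrm{def}(o,\sigma)=(\nu_o\otimes\nu_o)\{(y,y')\text{ bad for }\sigma\}.$$

**Lemma 6.3**

*For every filling $U$:*
$$\int_{U/\Gamma}\int_{\mathbb H}\mathrm{def}(o,\sigma_x)\,p(o,Dx)\,do\,dx\leqslant CV(U).$$

**Proof:** Fix $o_0\in\mathbb H$. Let $y_0$, $y_1$ and $y_2$ be independent with law $\nu_{o_0}$, let $T$ be the solid triangle that they span, and choose an orthonormal frame $\xi_0$ at $y_0$. We furnish the orthonormal frame bundle of $U$ with the product of the volume and the Haar probability measure of the fibre. A frame $\xi$ over $x\in U$ determines an isometry $g_\xi$ of $\mathbb H$ sending $\xi_0$ to $D\xi$. We say that $\xi$ is *obstructed* when $g_\xi T\not\subseteq\Omega_x$.

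For fixed $x$ and uniformly distributed $\xi$, the point $o=g_\xi o_0$ has density $p(o,Dx)$. Given $o$, the points $g_\xi y_1$ and $g_\xi y_2$ are independent with law $\nu_o$, and they form a good pair for $\sigma_x$ unless $\xi$ is obstructed. It therefore suffices to bound the expected measure, modulo $\Gamma$, of the set of obstructed frames. The frames lying over $\{b<s\}$ contribute at most $V(U)$.

Fix $T$. Let $\Delta\subseteq\mathbb R^2$ be the standard triangle, and let $\alpha:\Delta\rightarrow T$ be a parametrisation which sends $0$ to $y_0$ and is affine in the Klein model centred at $o_0$. It is $3\Lambda$-Lipschitz, where $\Lambda=\max_i(1-|y_i|^2)^{-1}$. Define:
$$F=\max(0,1-b/s).$$
Almost everywhere, $|\nabla F|^4\leqslant d^2\,1_{\{b<s\}}$.

Let $\xi$ be an obstructed frame over a point $x$ such that $b(x)\geqslant s$. Denote $u_\xi=F\circ\sigma_x\circ g_\xi\circ\alpha$, wherever this is defined, so that $u_\xi(0)=0$. Let $\lambda_0$ be the least number such that $g_\xi\alpha(\lambda_0\Delta)$ contains a point $y$ outside $\Omega_x$. Along the lift of $[Dx,y[$, $b$ tends to $0$. There thus exists $\lambda<\lambda_0$ such that $u_\xi$ takes a value greater than $1/2$ in $\lambda\Delta$. Morrey's inequality over $\lambda\Delta$ now yields:
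$$1\leqslant C\lambda^2\int_{\lambda\Delta}|\nabla u_\xi|^4\leqslant C\Lambda^4\int_\Delta N(\xi,q)^4\,dq.\tag{8}$$
Here $N(\xi,q)$ is the norm of the derivative of $F$ along the lifted triangle at the point $\sigma_x(g_\xi\alpha(q))$, and is taken to be zero when this point is not defined.

For fixed $q$, consider the parallel transport of $\xi$ along the lift of $g_\xi[y_0,\alpha(q)]$. This is an injective, equivariant, partially defined map of the frame bundle. It is locally a right translation of the unimodular group $\mathrm{Isom}(\mathbb H)$, and thus preserves the measure. In the transported frame, the tangent plane to the lifted triangle has coordinates independent of $\xi$. Now, the projection of a unit vector of $\mathbb R^d$ onto a uniformly distributed $2$-plane has fourth moment $8/(d(d+2))$. Integrating over all frames modulo $\Gamma$, we therefore obtain:
$$\int N(\xi,q)^4\,d\xi\leqslant\frac{8}{d(d+2)}\int_{U/\Gamma}|\nabla F|^4\leqslant 8V(U).$$
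By (8) and Fubini's theorem, the obstructed frames have measure at most $(1+C\Lambda^4)V(U)$. We conclude by taking expectations and applying (7). $\square$

## 7 - The Space of Sheets.

Let $U$ be a filling. For two sections $\sigma$ and $\sigma'$, let $a(o,\sigma,\sigma')$ be the $\nu_o$-measure of the set over which they are defined and equal. If $y$ lies in this set and $y'$ does not, then $(y,y')$ is bad for one of the two sections. Thus:
$$a(1-a)\leqslant\mathrm{def}(o,\sigma)+\mathrm{def}(o,\sigma').$$
Let $O_\sigma$ be the open set of all $o$ such that $\mathrm{def}(o,\sigma)<1/20$. It follows that, over $O_\sigma\cap O_{\sigma'}$:
$$a(o,\sigma,\sigma')<1/8\qquad\text{or}\qquad a(o,\sigma,\sigma')>7/8.\tag{9}$$
For each $o$, the second alternative therefore defines an equivalence relation amongst those sections for which $o\in O_\sigma$. We denote the class of $\sigma$ by $[o,\sigma]$, and we call it a **sheet** at $o$.

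Let $\mathcal W$ be the set of all sheets at all points, furnished with the charts $o\mapsto[o,\sigma]$, for $o\in O_\sigma$. Since $a$ is continuous in $o$, both alternatives of (9) are open conditions. Thus $\mathcal W$ is Hausdorff, and $D[o,\sigma]=o$ defines a local homeomorphism into $\mathbb H$, through which we pull back the hyperbolic metric. The group $\Gamma$ acts isometrically by:
$$\gamma[o,\sigma]=[\rho(\gamma)o,\ \gamma\circ\sigma\circ\rho(\gamma)^{-1}].$$
We define the invariant function $\phi:\mathcal W\rightarrow[0,1/20[$ by:
$$\phi(z)=\inf\{\mathrm{def}(o,\sigma)\text{ s.t. }[o,\sigma]=z\}.$$

**Lemma 7.1**

*For all $\epsilon\in\,]0,1/20[$, there exists $d_0(\epsilon)$ such that, if $d\geqslant d_0(\epsilon)$, then some connected component $W$ of $\mathcal W$ is a filling in which $E_1\subseteq\{\phi<\epsilon\}$.*

**Proof:** For $x\in E_1$, consider the radial section $\sigma_x$ of $E$, and let $\sigma^x$ be its restriction to the preimage of $E_1$. Since $E_1\subseteq U$, this is a section of $U$.

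Let $P$ be the half-space about $x$ given by Theorem 3.1 (ii), and let $P_1$ be the set of its points lying at distance greater than $1$ from its boundary. By Theorem 3.1 (i), $P_1\subseteq E_1$. Since $P$ is convex, for all $x'\in P_1$, $\sigma^{x'}$ coincides over $D(P_1)$ with the inverse of $D|_{P_1}$. Thus, by Lemma 6.2, for large $d$, $\mathrm{def}(Dx,\sigma^x)<\epsilon$, and the map:
$$\iota(x)=[Dx,\sigma^x]$$
is an equivariant local isometry of $E_1$ into $\mathcal W$. If $\iota(x)=\iota(x')$, then $Dx=Dx'$ and $\sigma^x(y)=\sigma^{x'}(y)$ for some $y$. Lifting $[y,Dx]$ from this common point shows that $x=x'$. Thus $\iota$ is an open embedding. Let $W$ be the component of $\mathcal W$ containing its image.

It remains to show that $\Gamma$ acts properly discontinuously. Consider two sheets $[o_1,\sigma_1]$ and $[o_2,\sigma_2]$. There exist compact subsets $K_i$ of $U$ such that $\nu_o(\sigma_i^{-1}(K_i))>9/10$ for all $o$ in some neighbourhood of $o_i$. Let $N_i$ be the corresponding chart neighbourhoods in $\mathcal W$. If $\gamma N_1$ meets $N_2$, then, by (9), $\gamma K_1$ meets $K_2$, and this holds for only finitely many $\gamma$. Since $\Gamma$ is torsion free, the action is also free. $\square$

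**Lemma 7.2**

*(i) $\phi$ is $4\sqrt d$-Lipschitz over $W$.*

*(ii) If $Rs\leqslant 1/2$ and $K(R)\phi(z)^{1/2}<1/20$, then $b_W(z)\geqslant Rs$, and $\phi\leqslant K(R)\phi(z)^{1/2}$ over $B(z,Rs)$.*

**Proof:** If $z=[o,\sigma]$ and $O_\sigma$ contains a ball about $o$, then the chart of $\sigma$ is the unique lift of this ball through $z$, and $\phi\leqslant\mathrm{def}(\cdot,\sigma)$ over it. We apply this to representatives whose defects at $o$ tend to $\phi(z)$. By Lemma 6.1 (i):
$$\phi(z')\leqslant\phi(z)+4\sqrt d\,\mathrm{dist}(z,z')$$
whenever the right hand side is less than $1/20$. This proves (i). In the same manner, (ii) follows from Lemma 6.1 (ii). $\square$

**Lemma 7.3**
$$\int_{W/\Gamma}\phi\leqslant CV(U).$$

**Proof:** For a sheet $z$ at $o$, let $C_z$ be the set of all $x\in U$ such that $a(o,\sigma_x,\sigma)>3/4$ for some representative $\sigma$ of $z$. These sets have the following three properties.

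First, if $z$ and $z'$ are distinct sheets at $o$, then $C_z$ and $C_{z'}$ are disjoint. Otherwise, two representatives would satisfy $a>1/2$, and would thus be equivalent by (9).

Second, $\int_{C_z}p(o,Dx)\,dx\geqslant 4/5$. Indeed, let $\sigma$ represent $z$. By Markov's inequality, for all $y$ in a set of $\nu_o$-measure at least $4/5$, the pair $(y,y')$ is good with probability greater than $3/4$ with respect to $y'$. For any such $y$, $\sigma(y)\in C_z$.

Third, $\mathrm{def}(o,\sigma_x)\geqslant\phi(z)$ for all $x\in C_z$. Indeed, either this defect is at least $1/20$, or, by (9), $\sigma_x$ represents $z$.

The set $\{(z,x)\text{ s.t. }x\in C_z\}$ is an invariant, open subset of $W\times U$. By the first property, $(z,x)\mapsto(Dz,x)$ embeds it equivariantly in $\mathbb H\times U$, preserving volume. An integral over its quotient by $\Gamma$ may be computed using a fundamental domain in either $W$ or $U$. Thus:
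$$\frac45\int_{W/\Gamma}\phi\leqslant\int_{W/\Gamma}\int_{C_z}\mathrm{def}(Dz,\sigma_x)\,p(Dz,Dx)\,dx\,dz\leqslant\int_{U/\Gamma}\int_{\mathbb H}\mathrm{def}(o,\sigma_x)\,p(o,Dx)\,do\,dx.$$
We conclude by Lemma 6.3. $\square$

**Theorem 7.4**

*For all $k$, there exists $d(k)$ such that, if $\Gamma$ has depth at most $k$ and $d\geqslant d(k)$, then, for every filling $U$ of finite collar volume, there exists a filling $U'$ such that:*
$$V(U')\leqslant\tfrac12V(U).$$

**Proof:** Let $L=L(k)$ be as in Theorem 5.2, and denote:
$$R=13L,\qquad K=K(R),\qquad\epsilon=(40K)^{-2},\qquad\epsilon'=(\epsilon/K)^2.$$
These numbers depend only on $k$. Suppose that $d\geqslant\max(4R^2,d_0(\epsilon))$, and let $W$ be as in Lemma 7.1. Let $U'$ be the connected component of $\{\phi<2\epsilon\}$ containing $E_1$. This is a filling. By Lemma 7.2 (ii), if $z\in U'$ and $\phi(z)<\epsilon'$, then $b_{U'}(z)\geqslant Rs\geqslant s$. Thus:
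$$\{b_{U'}<s\}\subseteq\{\epsilon'\leqslant\phi<2\epsilon\}.$$

Let $\chi$ be the function which equals $1$ over $[\epsilon',2\epsilon]$, vanishes outside $]\epsilon'/2,3\epsilon[$, and is affine over the two remaining intervals. Define $f=\chi\circ\phi$ over $W$. By Lemma 7.2 (i) and Lemma 7.3:
$$|\nabla f|\leqslant 8\sqrt d/\epsilon',\qquad\mathrm{Vol}(\{f>0\}/\Gamma)\leqslant 2CV(U)/\epsilon'.$$
Since $K\sqrt{3\epsilon}<1/20$, Lemma 7.2 (ii) shows that $b_W\geqslant 13L/\sqrt d$ over $\{f>0\}$. Theorem 5.2 therefore applies to $f$, and:
$$V(U')\leqslant\int_{W/\Gamma}f\leqslant\frac{16L}{d}\int_{W/\Gamma}|\nabla f|\leqslant\frac{256\,CL}{\epsilon'^2\sqrt d}\,V(U).$$
The last factor is at most $1/2$ once $d$ is sufficiently large in terms of $k$. $\square$

## 8 - Main Results.

**Proof of Theorem 1.1:** Let $n(k)=\max(d(k),k+1)$. If $\tilde M$ is conformally equivalent to $S^n$ or to $\mathbb R^n$, then the developing map is injective over $\tilde M$, so that $\Gamma=\pi_1(M)$. In the first case, $\Gamma$ is finite and torsion free, so that $M=S^n$. In the second case, $\Gamma$ has cohomological dimension $n>k$, which is excluded by Lemma 2.2. We may thus suppose that $M$ is of hyperbolic type.

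Starting from $E_1$ and applying Theorem 7.4 repeatedly, we obtain fillings of arbitrarily small collar volume. Assertion (i) follows by Lemma 3.3.

Through $\rho$, the group $\Gamma$ now acts freely and properly discontinuously on the open set $\mathrm{dev}(\hat M)$. Thus $\rho$ is faithful, its image is discrete, and $\mathrm{dev}(\hat M)$ is contained in the domain of discontinuity $\Omega$. Since $M$ is compact, it is a boundary component of the manifold:
$$N=(\mathbb H\cup\Omega)/\Gamma.$$
Since $N$ is aspherical and $n>k$, $H_n(N;\mathbb Z/2)=0$. If $N$ were non-compact, or had another boundary component, then there would be a proper arc joining $M$ to infinity or to that component. This arc would have non-zero intersection number with a parallel copy of $M$, which is absurd. Thus $N$ is compact and $\partial N=M$. This proves (ii) and (iii). $\square$

We now recall Wall's classification of stable thickenings [23]. Let $K$ be a finite, connected complex, and suppose that $d\geqslant\max(6,2\dim K+2)$. Consider compact, smooth $d$-manifolds $N$ furnished with a simple homotopy equivalence $K\rightarrow N$ and such that $\pi_1(\partial N)\rightarrow\pi_1(N)$ is an isomorphism. Such a manifold is determined up to diffeomorphism by the stable class of the pull-back of $TN$ to $K$.

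Suppose that $\Gamma=\pi_1(M)$ in Theorem 1.1, and let $N$ be as above. Then $\pi_1(\partial N)\rightarrow\pi_1(N)$ is an isomorphism. Being torsion free and convex cocompact, $\Gamma$ is word hyperbolic and has a finite classifying complex $K$. By [3], its Whitehead group vanishes, so that every homotopy equivalence $K\rightarrow N$ is simple. Wall's theorem thus applies to $N$ whenever $n\geqslant\max(5,2\dim K+1)$.

**Proof of Theorem 1.2:** Let $n_0=\max(n(2),5)$. In the first case, take $K$ to be a wedge of $g$ circles. Every stable vector bundle over $K$ is the stable tangent bundle of a boundary connected sum of $g$ linear disc bundles over $S^1$. Thus $N$ is diffeomorphic to such a sum.

In the second case, take $K=\Sigma$. Since $\Gamma$ is word hyperbolic, $\chi(\Sigma)<0$. Every stable vector bundle over $\Sigma$ is the stable tangent bundle of a linear $(n-1)$-disc bundle over $\Sigma$. Thus $N$ is diffeomorphic to such a bundle. In both cases, we conclude by taking boundaries. $\square$

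**Proof of Theorem 1.3:** Assertion (ii) follows from Theorem 1.1. Suppose that $\Gamma$ is a convex cocompact subgroup of $\mathrm{Isom}(\mathbb H^m)$, and let it act on $\mathbb H^{n+1}$, where $n\geqslant m+2$. Its limit set lies in a round subsphere of $S^n$ of codimension at least $3$. The domain of discontinuity is therefore simply connected, and its quotient belongs to $\mathcal M_n(\Gamma)$.

To prove finiteness, fix a finite classifying complex $K$ for $\Gamma$. For large $n$, every element of $\mathcal M_n(\Gamma)$ is the boundary of a manifold $N$ as above, and is determined by the stable class of $TN$ over $K$. By the hyperboloid model, $TN\oplus\mathbb R$ is isomorphic to the flat bundle with fibre $\mathbb R^{n+1,1}$ and holonomy $\rho$. The isomorphism class of this vector bundle over $K$ depends only on the path component of $\rho$ in $\mathrm{Hom}(\Gamma,O(n+1,1))$. This space is a real algebraic set, and so has only finitely many path components. $\square$

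## 9 - Bibliography.

[1] Agol I., The virtual Haken conjecture, *Doc. Math.* **18** (2013), 1045–1087

[2] Bakry D., Bolley F., Gentil I., Dimension dependent hypercontractivity for Gaussian kernels, *Probab. Theory Related Fields* **154** (2012), 845–874

[3] Bartels A., Lück W., Reich H., The $K$-theoretic Farrell-Jones conjecture for hyperbolic groups, *Invent. Math.* **172** (2008), 29–70

[4] Bergeron N., Haglund F., Wise D. T., Hyperplane sections in arithmetic hyperbolic manifolds, *J. London Math. Soc.* **83** (2011), 431–448

[5] Bowen L., Cheeger constants and $L^2$-Betti numbers, *Duke Math. J.* **164** (2015), 569–615

[6] Brown K. S., *Cohomology of groups*, Graduate Texts in Mathematics, **87**, Springer-Verlag, New York, (1982)

[7] Deng J., Locally conformally flat manifolds with positive scalar curvature: Kleinian groups, moduli spaces, and Euclidean rigidity, arXiv:2609.02267

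[8] Garland H., $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, *Ann. of Math.* **97** (1973), 375–423

[9] Goldman W. M., Conformally flat manifolds with nilpotent holonomy and the uniformization problem for $3$-manifolds, *Trans. Amer. Math. Soc.* **278** (1983), 573–583

[10] Gromov M., Singularities, expanders and topology of maps. Part 2, *Geom. Funct. Anal.* **20** (2010), 416–526

[11] Izeki H., Convex-cocompactness of Kleinian groups and conformally flat manifolds with positive scalar curvature, *Proc. Amer. Math. Soc.* **130** (2002), 3731–3740

[12] Kamishima Y., Conformally flat manifolds whose development maps are not surjective. I, *Trans. Amer. Math. Soc.* **294** (1986), 607–623

[13] Kannan R., Vempala S., Vetta A., On clusterings: good, bad and spectral, *J. ACM* **51** (2004), 497–515

[14] Kapovich M., Conformally flat metrics on $4$-manifolds, *J. Differential Geom.* **66** (2004), 289–301

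[15] Kaufman T., Kazhdan D., Lubotzky A., Isoperimetric inequalities for Ramanujan complexes and topological expanders, *Geom. Funct. Anal.* **26** (2016), 250–287

[16] Kuiper N. H., On conformally-flat spaces in the large, *Ann. of Math.* **50** (1949), 916–924

[17] Kuiper N. H., On compact conformally Euclidean spaces of dimension $>2$, *Ann. of Math.* **52** (1950), 478–490

[18] Kulkarni R. S., Pinkall U., A canonical metric for Möbius structures and its applications, *Math. Z.* **216** (1994), 89–129

[19] Matsumoto S., Foundations of flat conformal structure, In *Aspects of low-dimensional manifolds*, Adv. Stud. Pure Math., **20**, Kinokuniya, Tokyo, (1992)

[20] Merriman B., Bence J. K., Osher S. J., Motion of multiple junctions: a level set approach, *J. Comput. Phys.* **112** (1994), 334–363

[21] Schoen R., Yau S.-T., Conformally flat manifolds, Kleinian groups and scalar curvature, *Invent. Math.* **92** (1988), 47–71

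[22] Smith G., Moduli of flat conformal structures of hyperbolic type, arXiv:0804.0744

[23] Wall C. T. C., Classification problems in differential topology IV. Thickenings, *Topology* **5** (1966), 73–94

[24] Yau S.-T., Open problems in geometry, *Proc. Sympos. Pure Math.* **54**, Part 1 (1993), 1–28
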